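\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\tr}{tr}

\title{Running the High-Girth Triple Process to Its End\\ with One-sided Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The high-girth triple process builds a partial Steiner triple system on $n$ vertices by adding uniformly random triples for as long as the girth can be kept above a fixed $g$. Bohman and Warnke showed that it leaves at most $n^{2-\beta}$ pairs uncovered, for some small $\beta>0$. We determine the final number of uncovered pairs asymptotically: with high probability it is $(c_g+o(1))n^{3/2}$, for an explicit constant $c_g$. For instance, forbidding the Pasch configuration gives $c_6=\sqrt{e/8}$. After a short initial phase, our proof uses only an upper bound on the rate at which the girth condition rules out triples. We combine this bound with the differential equation method and a stability estimate for the degrees.
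\end{abstract}

\section{Introduction}\label{sec:intro}

The \textbf{girth} of a set of triples on $[n]:=\{1,\dots,n\}$ is the least $j\ge4$ such that some $j$ vertices contain at least $j-2$ of the triples. Girth greater than $4$ means that no pair is covered twice. Erd\H{o}s \cite{Erdos} asked for Steiner triple systems of arbitrarily large girth, and the following random process is the natural way to look for them. Fix $g\ge 4$ and start with no triples. In each step, add a triple chosen uniformly at random from those which keep the girth greater than $g$, and stop when there is none. This is the \textbf{high-girth triple process}. The set of pairs that are uncovered at the end is its \textbf{leave}.

Our running example is $g=6$. Here the process avoids two triples with a common pair, and it also avoids the \textbf{Pasch configuration} $\{123,145,246,356\}$.

Glock, K\"uhn, Lo and Osthus \cite{GKLO} proved that the leave has size $o(n^2)$ \textbf{with high probability} (w.h.p.), meaning with probability $1-o(1)$ as $n\to\infty$. The following bound was found independently.

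\begin{theorem}[Bohman and Warnke \cite{BW}]\label{thm:BW}
For each $g\ge4$ there is $\beta>0$ such that w.h.p.\ the leave has at most $n^{2-\beta}$ pairs.
\end{theorem}

A version of the process is a main ingredient in the solution of Erd\H{o}s's problem by Kwan, Sah, Sawhney and Simkin \cite{KSSS}, and the process led to the theory of conflict-free matchings \cite{DP,GJKKL}. The true size of the leave was left open in \cite{BW,GKLO}, the natural guess being $n^{3/2+o(1)}$. To our knowledge, Theorem~\ref{thm:BW} has remained the best bound for every $g\ge6$.

Much more is known for $g=4$ (equivalently $g=5$), where the process is \textbf{random triangle removal}. Bohman, Frieze and Lubetzky \cite{BFL} proved that its leave has size $n^{3/2+o(1)}$, and Joos and K\"uhn \cite{JK} found the exponent for the removal of any strictly balanced hypergraph. The constant for triangles was determined recently.

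\begin{theorem}[OpenAI \cite{OAI}]\label{thm:OAI}
For $g=4$, the size of the leave divided by $n^{3/2}$ converges in $L^2$ to $1/(2\sqrt2)$.
\end{theorem}

Keevash \cite{Keevash} has since proved a general theorem on the leave of random greedy hypergraph matching, under a stability assumption. In a matching process, a candidate is lost only when it overlaps an earlier choice. For $g\ge6$, a triple can also be lost because of several earlier choices, and this removes a constant proportion of the triangles of uncovered pairs.

Our main theorem, Theorem~\ref{thm:main}, determines the size of the leave asymptotically for every $g$. Before stating it, we explain how one-sided bounds enter the proof.

\subsection{Why One-sided Bounds Help}

Suppose that a proportion $p$ of the pairs is uncovered. In the running example, an uncovered pair then lies in about $np^2e^{-(1-p)^3}$ triples that can still be added. An uncovered pair is thus threatened by about $np^2$ triples, while a given triple is threatened through Pasch configurations by only about $np^3$. The second count is hard to track, and it cannot be concentrated once $p<n^{-1/3}$. However, as soon as $p$ is a small negative power of $n$, we need only an \emph{upper bound} on it.

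Bennett and MacRury \cite{BM} showed that the differential equation method can be run with upper bounds on expected changes, provided that the bounding system is \textbf{cooperative}: the bound for each variable is nondecreasing in the other variables. Their proof has a probabilistic part, which applies Freedman's inequality to a Doob decomposition, and a deterministic part, which is a comparison argument. Lemma~\ref{lem:onesided} below, which combines Freedman's inequality with Gr\"onwall's in continuous time, has a similar form.

The vector $\delta$ of relative errors in the degrees has drift close to $-B\delta$, where $B$ is a random nonnegative matrix with row sums near $2$. This system is not cooperative. The doubled system $(\delta,-\delta)$ is, but comparing with it multiplies errors by $p^{-2}$, which is far too much. We therefore split time into a bounded number of blocks. In each block we subtract the linear flow obtained by freezing $B$, and we apply the one-sided comparison only to the remainder. The frozen flow amplifies errors by just a power of $\log n$, and this too follows from upper bounds on subgraph counts.

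\section{Main Theorem}

Let $V(F)$ denote the union of a set $F$ of triples. We call a set $F$ of $m\ge2$ triples an \textbf{obstruction} if $|V(F)|\le m+2$, while every proper subset $F'$ with $|F'|\ge 2$ has $|V(F')|\ge|F'|+3$. The only obstruction with $m=2$ is the \textbf{diamond}, which consists of two triples with a common pair. If $m\ge3$, the definition implies that
\begin{equation}\label{eq:basic}
\begin{gathered}
\text{no two triples of $F$ share a pair, and}\\
V(F-T)=V(F)\text{ has exactly $m+2$ vertices for each }T\in F.
\end{gathered}
\end{equation}

Fix a finite family $\cF$ of pairwise non-isomorphic obstructions, none of them a diamond. A \textbf{copy} is a set of triples on $[n]$ isomorphic to a member of $\cF$. The \textbf{$\cF$-process} adds uniformly random triples subject to creating no diamond and no copy. Writing $\aut(F)$ for the number of automorphisms of $F$, put
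\[
\alpha_m:=\sum_{F\in\cF,\ |F|=m}\frac{6m}{\aut(F)},\qquad \alpha:=\sum_m\alpha_m .
\]
By double counting, each triple lies in $(\alpha_m+O(1/n))n^{m-1}$ copies with $m$ triples.

\begin{theorem}\label{thm:main}
W.h.p.\ the leave of the $\cF$-process has size
\[
\left(\frac{e^{\alpha/2}}{2\sqrt2}+o(1)\right)n^{3/2}.
\]
\end{theorem}

\begin{Remark}[The Known Case]
For $\cF=\emptyset$ we recover Theorem~\ref{thm:OAI}, with convergence in probability. That case is not new, and our proof does not rely on it.
\end{Remark}

\begin{Remark}[Borrowed Ideas]
The variables of Section~\ref{sec:early} are those of \cite{BW,GKLO}. The moment bounds of Section~\ref{sec:counts} follow a standard approach \cite{JOR,KSSS}, and splitting a matrix over vertex links goes back to Garland \cite{Garland}. The plan of Section~\ref{sec:end} (an independent tree model, a stability estimate, and a bound on collisions) is the one used for matchings in \cite{Keevash}; see also \cite{OAI,Spencer}. We claim no novelty for that plan. Our main task is to bring the constrained process to the point where it can be carried out.
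\end{Remark}

\begin{corollary}[of Theorem~\ref{thm:main}]
For each $g\ge4$, w.h.p.\ the leave of the high-girth triple process has size $(c_g+o(1))n^{3/2}$, where
\[
c_g=\frac1{2\sqrt2}\exp\left(\sum_F\frac{3|F|}{\aut(F)}\right)
\]
and $F$ runs over the isomorphism types of obstructions with $3\le|F|\le g-2$. In particular, $c_6=\sqrt{e/8}$.
\end{corollary}

\begin{proof}
The girth is at most $g$ exactly when, for some $2\le m\le g-2$, there are $m$ triples on at most $m+2$ vertices. A minimal such set is an obstruction, so Theorem~\ref{thm:main} applies. For $g=6$, the sum has one term, from the Pasch configuration, which has $4$ triples and $24$ automorphisms.
\end{proof}

\section{Proving Theorem~\ref{thm:main}: Tracking the Process}\label{sec:track}

In this section we follow the process until each uncovered pair lies in about $n^\eps$ triples that can still be added. Here $\eps>0$ is a constant which is sufficiently small in terms of $\cF$. Implicit constants may depend on $\cF$. They depend on $\eps$ only in Sections~\ref{sec:stable} and~\ref{sec:late}, and in the quantity $K$ below.

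A triple is \textbf{selected} if it has been added, and \textbf{available} if it can be added next. We work in continuous time $s\ge0$. Define
\[
p:=e^{-s},\qquad q:=\exp\Big(-\sum_m\alpha_m(1-p)^{m-1}\Big),\qquad r:=\frac1{np^2q},
\]
and
\[
\varphi:=-q'/q=p\sum_m\alpha_m(m-1)(1-p)^{m-2}.
\]
Then $e^{-\alpha}\le q\le1$, $0\le\varphi=O(p)$ and $r'=(2+\varphi)r$. We select each available triple at rate $r(s)$. The resulting sequence of triples is the $\cF$-process.

Two distinct available triples \textbf{threaten} each other if selecting one makes the other unavailable. This happens when they share a pair, or when they lie in a copy whose other triples are all selected. By \eqref{eq:basic}, these two cases are exclusive. Let $H_T$ be the set of triples threatening $T$ in the second way, and let $A_e$ be the set of available triples containing the pair $e$. For uncovered $e$ and available $T$, put
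\[
h_T:=|H_T|,\qquad \delta_e:=r|A_e|-1 .
\]
For $1\le a\le m-1$, let $X_{T,m,a}$ count the copies $F\ni T$ with $m$ triples in which $a$ triples of $F-T$ are available and the rest of $F-T$ is selected. Its scaled version and the predicted value of that version are
\[
Y_{T,m,a}:=(r/p)^aX_{T,m,a},\qquad y_{m,a}:=\alpha_m\binom{m-1}{a}(1-p)^{m-1-a}.
\]
We set all three quantities to $0$ when $a=m$. Note that $y_{m,a}'=(a+1)p\,y_{m,a+1}$ and $p\sum_my_{m,1}=\varphi$.

Let $B=B(s)$ be the symmetric matrix, indexed by uncovered pairs, with $B_{ef}=r$ if $e\ne f$ lie in a common available triple, and $B_{ef}=0$ otherwise. Row $e$ has sum $2(1+\delta_e)$. We write $\|\cdot\|$ for the maximum norm of a vector and for the corresponding operator norm. The Euclidean versions are written $\|\cdot\|_2$.

Our parameters are
\[
\theta:=n^{-\eps/4},\qquad \Lambda:=(\log n)^{C_0},\qquad s_0:=\eps\log n,\qquad r(\sigma)=n^{-\eps},
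\]
where $C_0$ is large in terms of $\cF$ and the last equation defines $\sigma$. We have $s_0<\sigma\le\frac12\log n$. Let $\tau$ be the infimum of the times in $[0,\sigma]$ at which one of the following fails, with $\tau:=\sigma$ if there is no such time. The conditions are required for all uncovered $e$, all available $T,T'$, and all $1\le a\le m-1$.
\begin{itemize}
\item[(A)] $|\delta_e|\le\theta$.
\item[(B)] If $s\le s_0$, then $|Y_{T,m,a}-y_{m,a}|\le\theta$.
\item[(C1)] If $e\not\subset T$, then $T$ threatens at most $\Lambda$ triples of $A_e$.
\item[(C2)] $h_T\le\Lambda(1+np^3)$.
\item[(C3)] If $T\ne T'$, then at most $\Lambda n^{a-1}$ copies contain $T$, $T'$ and at most $a$ other unselected triples.
\item[(C4)] There are at most $\Lambda n^{a-1}$ choices of $(F,F')$ such that $F$ is counted by $X_{T,m,a}$, and $F'\ne F$ is a copy or a diamond with exactly two unselected triples, one in $F-T$ and the other in $(F-T)\cup\{T'\}$.
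\end{itemize}
By right-continuity, to prove that a condition does not stop the process it is enough to verify it with a factor of $2$ to spare up to and including time $\tau$.

\begin{proposition}\label{prop:track}
There is $K=(\log n)^{O(1)}$ such that w.h.p.\ $\tau=\sigma$ and, at time $\sigma$, the following hold: $\|\delta\|\le\theta$; there are $(1+o(1))n^2p/2$ uncovered pairs; and $\|e^{-tB}\|\le K$ for all $0\le t\le\log n$.
\end{proposition}

We record two facts which hold before time $\tau$. First,
\begin{equation}\label{eq:overlap}
\text{any two of the sets $A_e$, $H_T$ with different indices share $O(\Lambda)$ triples.}
\end{equation}
Indeed, $|A_e\cap A_f|\le1$. The set $A_e\cap H_T$ is empty if $e\subset T$, and is bounded by (C1) otherwise. The set $H_T\cap H_{T'}$ is bounded by (C4) with $a=1$. Second, (C4) with $a=1$ and $T'=T$ bounds how often two copies give the same element of $H_T$. Hence
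\begin{equation}\label{eq:h}
rh_T=p\sum_mY_{T,m,1}+O(r\Lambda).
\end{equation}

\subsection{The One-sided Comparison}

Each variable that we study is absolutely continuous between selections. Its \textbf{drift} is its derivative, plus the sum of (rate)$\times$(jump) over the possible next selections. The variable minus the integral of its drift is a martingale.

We use Freedman's inequality \cite{Freedman} in its continuous-time form \cite[Appendix B]{SW}. If a martingale $M$ starts at $0$, has jumps of size at most $b$, and has predictable quadratic variation at most $v$, then
\[
\Pr(\sup|M|\ge\lambda)\le2\exp\left(-\frac{\lambda^2}{2(v+b\lambda)}\right).
\]

\begin{lemma}\label{lem:onesided}
Fix $0\le s_1\le s_2\le\sigma$, $0<b\le1$ and $L,\eta\ge0$. Let $(Z_j)$ be a family of $n^{O(1)}$ adapted processes on $[s_1,s_2]$ satisfying
\begin{enumerate}
\item The `Boundedness Hypothesis': each jump of $Z_j$ has size at most $b$, and the sum of (rate)$\times|$jump$|$ over the possible next selections is always $O(1)$.
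\end{enumerate}
Outside an event of probability $\exp(-\Omega(\log^2n))$, every outcome which satisfies
\begin{enumerate}\setcounter{enumi}{1}
\item The `Trend Hypothesis': the drift of each $Z_j$ is always at most $L\max_iZ_i^++\eta$,
\item The `Initial Condition': $Z_j(s_1)\le\eta$ for each $j$,
\end{enumerate}
also satisfies $Z_j(s)\le(\eta+\sqrt b)(\log n)^2e^{L(s-s_1)}$ for all $j$ and $s\in[s_1,s_2]$.
\end{lemma}

\begin{proof}
For the probabilistic part, the martingale part of $Z_j$ has predictable quadratic variation $O(b\log n)$. By Freedman's inequality and a union bound, we may assume that all these martingales stay below $\sqrt b\log^2n$. For the deterministic part, $D:=\max_jZ_j^+$ then satisfies
\[
D(s)\le\eta(1+\sigma)+\sqrt b\log^2n+L\int_{s_1}^sD,
\]
and Gr\"onwall's inequality gives the claim.
\end{proof}

We always apply the lemma to a family of variables together with their negatives, with the following convention. Every variable is frozen at time $\tau$. A variable attached to a pair $e$ is also frozen when $e$ is covered, and the jump at that moment is suppressed. A variable attached to a triple $T$ is frozen when $T$ ceases to be available, and the jump caused by selecting $T$ itself is suppressed. This changes no value while $e$ is uncovered or $T$ is available.

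For $T\in A_e$, write $e',e''$ for the other two pairs of $T$. Selections which do not cover $e$ remove $T$ from $A_e$ at rate $r(|A_{e'}|+|A_{e''}|-2+h_T)$. Since $r'=(2+\varphi)r$, for fixed weights $(w_T)$ we obtain
\begin{equation}\label{eq:drift}
\text{drift of }\ r\sum_{T\in A_e}w_T\ =\ -r\sum_{T\in A_e}w_T\big(\delta_{e'}+\delta_{e''}+rh_T-\varphi-2r\big).
\end{equation}
By (C1), the jumps of this variable are at most $r\Lambda\max|w_T|$. Taking all $w_T=1$ gives the drift and jumps of $\delta_e$.

\subsection{Upper Bounds on Counts}\label{sec:counts}

Let $\cS$ and $\cA$ be sets of triples, and let $E$ be a set of pairs which includes all pairs of the triples in $\cA$. Let $\mathcal E(s)$ be the event that, at time $s$, all of $\cS$ is selected, all of $E$ is uncovered, and all of $\cA$ is available.

\begin{lemma}\label{lem:joint}
There is $\kappa=1+O(\theta\log n)$, with $\kappa\ge1$, such that the following holds whenever $|\cS|+|E|+|\cA|\le n^{\eps/2}$. There is a nonnegative supermartingale $\Psi$ with $\Psi(0)\le(2e^\alpha/n)^{|\cS|}$ and
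\[
\mathbf 1_{\mathcal E(s)}\le(\kappa p)^{|E|}(\kappa q)^{|\cA|}\,\Psi(s)\qquad\text{for all }s\le\tau.
\]
In particular, $\Pr(\mathcal E(s),\ \tau\ge s)\le(2e^\alpha/n)^{|\cS|}(\kappa p)^{|E|}(\kappa q)^{|\cA|}$.
\end{lemma}

\begin{proof}
We may assume that the triples of $\cS$ share no pair with each other or with $E$, since otherwise the event is impossible. Call a triple of $\cS$ \emph{open} if its three pairs are uncovered, and let $o(s)$ be the number of open triples. Put $\psi:=2e^{\alpha}/(np^2)\ge2r$ and $\theta':=C\theta$, for a large constant $C$. Define
\[
\Psi(s):=\psi^{o(s)}\,(pe^{\theta's})^{-|E|}\,(qe^{\theta's})^{-|\cA|}
\]
as long as $E$ is uncovered, $\cA$ is available, and each triple of $\cS$ is open or selected. Otherwise put $\Psi(s):=0$. We stop $\Psi$ at $\tau$, and take $\kappa:=e^{\theta'\sigma}$. It remains to check that the drift is nonpositive.

Let $E'$ consist of $E$ and the pairs of the open triples, and let $\mathcal U$ be the union of the sets $A_e$ for $e\in E'$ and $H_T$ for $T\in\cA$. We have $r|A_e|\ge1-\theta$. We also have $rh_T\ge\varphi-O(\theta)$. This follows from (B) and \eqref{eq:h} if $s\le s_0$, and from $\varphi=O(p)$ otherwise. By \eqref{eq:overlap}, the Bonferroni inequality and $r\Lambda n^{\eps/2}\le\theta$,
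\[
r|\mathcal U|\ge(1-\theta')(3o(s)+|E|)+(\varphi-\theta')|\cA|.
\]
Selecting an open triple of $\cS$ changes $\Psi$ to at most $\Psi/\psi$. Selecting any other member of $\mathcal U$ changes it to $0$, and the remaining selections do not change it. So the drift is at most $\Psi$ times
\[
2o(s)+(1-\theta')|E|+(\varphi-\theta')|\cA|+o(s)\frac r\psi-r|\mathcal U|\ \le\ o(s)\big(\tfrac52-3(1-\theta')\big)\ \le\ 0.\qedhere
\]
\end{proof}

A \textbf{template} is a vertex set $W$ with a set of roots $W_0\subseteq W$, a set $\cS$ of triples and a set $E$ of pairs. Given an injection $W_0\to[n]$, an \textbf{extension} is an injection $W\to[n]$ which agrees with it, maps $\cS$ to selected triples, and maps $E$ to uncovered pairs. For $W_0\subseteq W'\subseteq W$, the \textbf{exponent} of $W'$ is
\[
x(W'):=|W\setminus W'|-|\{T\in\cS:T\not\subseteq W'\}|.
\]

\begin{lemma}\label{lem:ext}
Fix a template. W.h.p., for all images of the roots and all $s\le\tau$, the number of extensions is $O((\log n)^{2|W|}\mu(s))$, where
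\[
\mu(s):=\max_{W'}\,n^{x(W')}p^{|\{e\in E:\ e\not\subseteq W'\}|}.
\]
\end{lemma}

\begin{proof}
Fix the images of the roots and an integer $0\le i\le\sigma$. Let $Z(s)$ be the number of extensions and let $M:=\lceil\log^2n\rceil$. An $M$-tuple of injections requires a set $\cS^*$ of triples to be selected and a set $E^*$ of pairs to be uncovered. By Lemma~\ref{lem:joint}, for $s\in[i,i+1]$ with $s\le\tau$, the power $Z(s)^M$ is bounded by a nonnegative supermartingale whose initial value is at most
\[
\sum_{M\text{-tuples}}(2e^\alpha/n)^{|\cS^*|}(2e^{-i})^{|E^*|}.
\]
We sum over the injections one at a time. For the next injection, let $W'$ consist of the roots and the vertices mapped to previously used vertices. Given $W'$, there are at most $(M|W|)^{|W|}n^{|W\setminus W'|}$ choices, and each triple or pair not inside $W'$ gives a new requirement. So the sum is at most $(CM^{|W|}\mu(i))^M$ for a constant $C$.

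By the maximal inequality, $Z$ exceeds $eCM^{|W|}\mu(i)$ in this window with probability at most $e^{-M}$. Since $\mu(i)=O(\mu(s))$ there, a union bound finishes the proof.
\end{proof}

\begin{lemma}\label{lem:crude}
W.h.p.\ (C1)--(C4) hold with $\Lambda/2$ in place of $\Lambda$ for all $s\le\tau$.
\end{lemma}

\begin{proof}
For an obstruction $F$ and $U\subseteq V(F)$, put
\[
\df_F(U):=|V(F)\setminus U|-|\{T\in F:T\not\subseteq U\}|.
\]
We have $\df_F(U)=0$ if $U=V(F)$ or $U\in F$. Any other $U$ with $|U|\ge3$ contains at most $|U|-3$ triples of $F$, so $\df_F(U)\le-1$. Each of the four conditions involves a bounded number of templates, and we apply Lemma~\ref{lem:ext} to all of them.

(C1) At most three triples of $A_e$ share a pair with $T$. A triple $T^*\in A_e\cap H_T$ gives an extension with $W=V(F)$, roots $T\cup e$ and $\cS=F-T-T^*$. There are at least four roots, so $x(W')=\df_F(W')+\mathbf 1[T^*\not\subseteq W']\le0$.

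(C2) Take roots $T$ and $\cS=F-T-T^*$, and let $E$ be the pairs of $T^*$. The choice $W'=T$ contributes $np^3$. Every other $W'$ has $x(W')\le0$, as above.

(C3) Take roots $T\cup T'$, of which there are at least four. Then $x(W')\le\df_F(W')+a\le a-1$, unless $W'=V(F)$, in which case $x(W')=0$.

(C4) Take $W=V(F)\cup V(F')\cup T'$ and roots $T\cup T'$, and let $\cS$ be the selected triples of $F\cup F'$. Given $W'$, put
\[
U:=W'\cap V(F),\qquad U':=(W'\cup V(F))\cap V(F').
\]
Both unselected triples of $F'$ lie in $U'$, so $|U'|\ge4$. The triples of $F'$ not inside $U'$ are selected, are not in $F$, and are not inside $W'$. Therefore
\begin{equation}\label{eq:twostep}
x(W')\le\Big(\df_F(U)+|\{\text{available triples of $F$ not inside }U\}|\Big)+\df_{F'}(U').
\end{equation}
The first term is at most $a$, and is at most $a-1$ unless $U=T$. The second is at most $0$, and is at most $-1$ unless $U'=V(F')$. So we may assume that $U=T$ and $U'=V(F')$. It now suffices to find a triple of $F'$ which is neither in $F$ nor inside $W'$. Such a triple is selected and was not counted in \eqref{eq:twostep}, so it gives $x(W')\le a-1$.

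Suppose that there is none. Then the set $\cG$ of triples of $F'$ not inside $W'$ is contained in $F-T$. It contains a triple $T_1$, since $F'$ meets $F-T$ and $U=T$.

If $F'$ is a diamond, its other triple is not in $F$ by \eqref{eq:basic}, so it lies inside $W'$. The common pair of the diamond then lies in $W'\cap V(F)=T$. Thus $T_1$ and $T$ share a pair, contrary to \eqref{eq:basic}.

If $F'$ is a copy, put $U'':=V(F')\cap W'$ and $R:=V(F')\setminus W'\neq\emptyset$. An obstruction cannot be a proper subset of $F$, so $\cG\ne F'$ and $|U''|\ge3$. Hence $|\cG|=|R|-\df_{F'}(U'')\ge|R|$. The subset $\cG+T$ of $F$ has at least $|R|+1\ge2$ triples, all inside the set $R\cup T$ of size $|R|+3$. This forces $\cG+T=F$ and $|\cG|=|R|$. Then $\df_{F'}(U'')=0$, so $U''$ is a triple and $F'=\cG+U''$. By \eqref{eq:basic}, $V(F)=V(\cG)=V(F')$. It follows that $U''=T$ and $F'=F$, a contradiction.
\end{proof}

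\subsection{The Early Phase}\label{sec:early}

\begin{lemma}\label{lem:early}
W.h.p.\ $\tau>s_0$, and all $|\delta_e|$ and $|Y_{T,m,a}-y_{m,a}|$ are at most $n^{-1/5}$ on $[0,s_0]$.
\end{lemma}

\begin{proof}
Let $D$ be the largest of these absolute values, and consider times $s<\min\{\tau,s_0\}$. Here $r=O(n^{2\eps-1})$ and $rn/p=O(n^{3\eps})$. By \eqref{eq:h} we have $rh_T=\varphi+O(D+r\Lambda)$. So \eqref{eq:drift} shows that $\delta_e$ has drift $O(D+r\Lambda)$.

A copy counted by $X_{T,m,a}$ stops being counted when one of its $a$ available triples other than $T$ is selected or becomes unavailable. These triples have $3a$ distinct pairs. By \eqref{eq:overlap}, this happens at rate $a(3+\varphi)+O(D+r\Lambda)$.

A copy starts being counted when it was counted by $X_{T,m,a+1}$, one of its $a+1$ available triples other than $T$ is selected, and the other $a$ stay available. By (C4), the last requirement fails for only $O(\Lambda n^a)$ choices of the copy and the selected triple. So copies are gained at rate $r(a+1)X_{T,m,a+1}-O(r\Lambda n^a)$.

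The logarithmic derivative of $r/p$ is $3+\varphi$, and $Y_{T,m,a}=O(1)$ by (B). Hence the drift of $Y_{T,m,a}-y_{m,a}$ is
\[
(a+1)p\,(Y_{T,m,a+1}-y_{m,a+1})+O\big(D+r\Lambda(rn/p)^a\big).
\]
Selecting $T'\ne T$ changes $X_{T,m,a}$ by $O(\Lambda n^{a-1})$: copies containing $T'$ are bounded by (C3), and the others by (C4).

For small $\eps$, Lemma~\ref{lem:onesided} therefore applies with $b=\eta=n^{-1/2}$ and a constant $L$ depending only on $\cF$. The initial errors are $O(1/n)$. We get $D\le2n^{-1/4+L\eps}\log^2n\le n^{-1/5}$ up to time $\min\{\tau,s_0\}$. Together with Lemma~\ref{lem:crude}, this gives $\tau>s_0$.
\end{proof}

\subsection{Stability of the Frozen Flow}\label{sec:stable}

\begin{lemma}\label{lem:stable}
There is $K=(\log n)^{O(1)}$ such that the following holds w.h.p.\ for each fixed $s\le\sigma$. If $\tau\ge s$ and $\|\delta(s)\|\le\theta$, then $\|e^{-tB(s)}\|\le K$ for all $0\le t\le\log n$.
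\end{lemma}

\begin{proof}
The \textbf{star} of a vertex $u$ is the set of uncovered pairs containing $u$. We ignore vertices with empty stars. Let $B_u$ be the restriction of $B$ to the star of $u$, and let $\Pi_u$ be the orthogonal projection onto the constant vectors on that star. Extending these matrices by zeros, we have $B=\sum_uB_u$.

\emph{The probabilistic part.} Put $k:=\lceil1/\eps\rceil$ and $M:=\lfloor n^{\eps/3}\rfloor$. The trace $Z_u:=\tr B_u^{2k}$ is $r^{2k}$ times the number of closed walks $w_1,\dots,w_{2k}$ for which every triple $uw_iw_{i+1}$ is available. We call the pairs $uw_i$ spokes, and the pairs $w_iw_{i+1}$ rim pairs.

We bound $\E[Z_u^M\mathbf 1_{\tau\ge s}]$ by Lemma~\ref{lem:joint}, summing over the $M$ walks one at a time. Up to a factor $\kappa^{6k}$, the next walk has weight $r^{2k}$, times $p$ for each new pair and $q$ for each new triple. Suppose that it has $v$ new vertices and $j$ previously used vertices. We use $np^2=O(1/r)$, $r\le n^{-\eps}$ and $p\ge n^{-1/2}$.
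\begin{itemize}
\item Walks with $v=2k$ contribute at most $(np^2qr)^{2k}=1$.
\item Walks with $j=0$ and $v<2k$ whose rim pairs contain a cycle have $v$ spokes and at least $v$ rim pairs. They contribute $O((np^2)^vr^{2k})=O(r)$.
\item Walks with $j=0$ whose rim pairs form a tree have $v\le k+1$. They contribute $O(r^{k-1}/p)=O(n^{-\eps})$.
\item Walks with $j\ge1$ have $v\le2k-j$. They have $v$ new spokes and, by connectivity, at least $v$ new rim pairs. They contribute $O(M^j(np^2)^vr^{2k})=O(Mr)$.
\end{itemize}
Thus $\E[Z_u^M\mathbf 1_{\tau\ge s}]\le(1+O(\theta\log n))^M$. Since $M\theta$ is a positive power of $n$, Markov's inequality shows that w.h.p.\ either $\tau<s$ or $Z_u\le1+\theta\log^2n$ for all $u$.

\emph{The deterministic part.} Work on the star of $u$, and put $C_u:=(I-\Pi_u)B_u(I-\Pi_u)$. The row sums of $B_u$ are within $\theta$ of $1$, so $\|(B_u-I)\Pi_u\|_2\le\theta$. This gives $\|B_u-\Pi_u-C_u\|_2\le3\theta$. By Weyl's inequality,
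\[
(1-3\theta)^{2k}+\big((\|C_u\|_2-3\theta)^+\big)^{2k}\le Z_u\le1+\theta\log^2n .
\]
Hence $\|B_u-\Pi_u\|_2\le\lambda:=n^{-\eps/(10k)}$. Write $B=B_*+G$, where $B_*:=\sum_u\Pi_u$ is positive semidefinite. Each pair lies in two stars, so $\|G\|_2\le2\lambda$ and $\|G\|\le5$. For $t\le\log n$ we also have $\|e^{-tB_*}\|_2\le1$ and $\|e^{-tB}\|_2\le e^{2\lambda t}\le2$.

We can factor $B_*=SR$. Here $(Rx)(u)$ is the average of $x$ over the star of $u$, and $(Sy)(uv)=y(u)+y(v)$. Then $RS=I+P$ for a stochastic matrix $P$, so $\|e^{-tRS}\|\le e^{-t}e^{t}=1$. The identity
\[
e^{-tB_*}=I-S\Big(\int_0^te^{-t'RS}\,dt'\Big)R
\]
now gives $\|e^{-tB_*}\|\le1+2t$.

Finally, iterate Duhamel's formula
\[
e^{-tB}=e^{-tB_*}-\int_0^te^{-t'B_*}Ge^{-(t-t')B}\,dt'
\]
a total of $J:=\lceil20k/\eps\rceil$ times. The term with $j<J$ factors $G$ has norm at most $(5t)^j(1+2t)^{j+1}$. The remainder has Euclidean norm at most $2(2\lambda t)^J$, where $\lambda^J\le n^{-2}$. The dimension is at most $n^2$, so $\|\cdot\|\le n\|\cdot\|_2$ and the remainder has norm $o(1)$. Summing these bounds proves the lemma.
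\end{proof}

\subsection{The Late Phase}\label{sec:late}

\begin{proof}[Proof of Proposition~\ref{prop:track}]
For $s_0\le s<\tau$ we have $p,r\le n^{-\eps}$. All that we know about $h_T$ is that it is nonnegative and satisfies (C2). This gives
\begin{equation}\label{eq:small}
|rh_T-\varphi-2r|=O(\Lambda n^{-\eps}).
\end{equation}

Choose times $s_0<s_1<\dots<s_\ell=\sigma$ with gaps at most $\frac{\eps}{40}\log n$ and $\ell=O(1)$. We show by induction on $i$ that w.h.p.\ $\tau\ge s_i$ and
\[
\|\delta(s_i)\|\le D_i:=(2K)^in^{-2\eps/5}.
\]
Note that $KD_i=o(\theta)$ for all $i\le\ell$. The case $i=0$ is Lemma~\ref{lem:early}.

For the inductive step, condition on a history up to time $s_i$ which satisfies these bounds and the conclusion of Lemma~\ref{lem:stable}. For $s\in[s_i,s_{i+1}]$, put
\[
B^\circ:=B(s_i),\qquad \gamma(s):=e^{-(s-s_i)B^\circ}\delta(s_i).
\]
The function $\gamma$ is now deterministic, and $\|\gamma(s)\|\le KD_i\le\theta$.

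First fix a vector $w$ with $\|w\|\le\theta$, and consider
\[
(B(s)w)_e=r\sum_{T\in A_e}(w_{e'}+w_{e''}).
\]
By \eqref{eq:drift}, (A) and \eqref{eq:small}, its drift is $O(\theta^2)=O(n^{-\eps/2})$. Its jumps are at most $2r\Lambda\theta\le n^{-\eps}$. By Lemma~\ref{lem:onesided} with $L=0$, it stays within $O(n^{-\eps/2}\log^2n)$ of its initial value $(B^\circ w)_e$.

Apply this to all $w=\gamma(s')$, with $s'$ in a grid of spacing $1/n$. Since $\gamma$ is $O(1)$-Lipschitz and $\|B\|\le3$, w.h.p.
\begin{equation}\label{eq:freeze}
(B(s)\gamma(s))_e-(B^\circ\gamma(s))_e=O(n^{-\eps/2}\log^2n)
\end{equation}
for all $s<\tau$ in the block and all $e$ uncovered at time $s$.

Now put $\rho_e:=\delta_e-\gamma_e$, which is $0$ at time $s_i$. By \eqref{eq:drift}, \eqref{eq:small} and \eqref{eq:freeze}, its drift is
\[
-(B\delta)_e+(B^\circ\gamma)_e+O(\Lambda n^{-\eps})=-(B\rho)_e+O(n^{-\eps/2}\log^2n).
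\]
So the variables $\pm\rho_e$ satisfy the Trend Hypothesis with $L=3$ and $\eta=O(n^{-\eps/2}\log^2n)$. Their jumps are at most $\Lambda n^{-\eps}$. Lemma~\ref{lem:onesided} gives
\[
\|\rho(s)\|\le(\log n)^{O(1)}\,n^{-\eps/2+3\eps/40}\le n^{-2\eps/5}
\]
up to time $\min\{\tau,s_{i+1}\}$. Thus $\|\delta(s)\|\le KD_i+n^{-2\eps/5}\le D_{i+1}$ on this interval. Together with Lemma~\ref{lem:crude}, this shows that $\tau\ge s_{i+1}$ and completes the induction. Applying Lemma~\ref{lem:stable} once more gives the required bound on $e^{-tB(\sigma)}$.

It remains to estimate the number $N$ of uncovered pairs. Before time $\tau$, (A) shows that if any pair is uncovered then at least $1/r\ge n^\eps$ pairs are. Since $N$ falls in steps of $3$, it never reaches $0$ in this period. Selections occur at rate $(1+O(\theta))N/3$. So $\log\big(N/(p\binom n2)\big)$ starts at $0$, has jumps $O(n^{-\eps})$, and has drift $O(\theta)$. By Lemma~\ref{lem:onesided} with $L=0$, w.h.p.\ it is $o(1)$ at time $\sigma$.
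\end{proof}

\section{Recovering the Final Leave}\label{sec:end}

In this section, all quantities and the words ``available'' and ``uncovered'' refer to time $\sigma$. Put $d:=1/r=np^2q=n^\eps$. The number of uncovered pairs is $N=(1+o(1))n^2p/2=\Theta(n^{3/2}\sqrt d)$. Exponents in expressions $d^{O(1)}$ depend only on $\cF$.

We need two more properties of the state at time $\sigma$. Call an available triple \textbf{endangered} if it lies in a copy whose triples are all selected or available. Such a copy has $a\ge2$ available triples. Since $np^3\le1$, Lemma~\ref{lem:joint} shows that the expected number of these copies, on the event $\tau=\sigma$, is
\[
\sum_{a\ge2}O\big(n^2(np^3)^a\big)=O(nd^3).
\]

Next, let $\mathcal C_j$ count the \textbf{cycles} of length $j\ge3$. These are sequences $f_0,T_1,f_1,\dots,T_j,f_j$ with $f_j=f_0$, in which $f_{i-1},f_i$ are distinct pairs of the available triple $T_i$, and the triples have $2j$ distinct pairs in total. The last triple is determined by $f_{j-1}$ and $f_0$, so there are at most $n(2n)^j$ candidates. For $j\le\log_2n$, Lemma~\ref{lem:joint} gives $\E[\mathcal C_j\mathbf 1_{\tau=\sigma}]\le n(4e^\alpha d)^j$. For larger $j$, the bound $\|\delta\|\le\theta$ gives $\mathcal C_j\le n^2(4d)^j\le n(8d)^j$.

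By Markov's inequality, w.h.p.
\begin{equation}\label{eq:sparse}
\text{at most $nd^4$ triples are endangered, and }\ \mathcal C_j\le nd\,(8e^\alpha d)^j\text{ for all }j\ge3.
\end{equation}
From now on we condition on a state satisfying \eqref{eq:sparse} and Proposition~\ref{prop:track}. To generate the rest of the process, give the available triples independent uniform \textbf{priorities} in $[0,1]$. Go through them in increasing order of priority, and select each one that can still be added.

\subsection{The Independent Model}

For an uncovered pair $e$, define a labelled tree whose root is a pair node with label $e$. A pair node with label $f$ has one child for each triple of $A_f$, except the label of its own parent. A triple node has two children, labelled by the pairs of its triple other than the label of its parent. The \textbf{successors} of a triple node are its grandchildren.

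In the \textbf{independent model}, all triple nodes receive independent uniform priorities. A triple node \textbf{succeeds} if no successor of smaller priority succeeds. The root \textbf{survives} if none of its children succeeds. These notions are almost surely well defined, because the expected number of decreasing chains of length $j$ below a node is at most $(4d)^j/j!$.

Let $\chi_{T,e}(t)$ be the probability that a node with label $T$, whose parent has label $e$, has priority less than $t$ and succeeds. By independence,
\[
\chi_{T,e}(t)=\int_0^t\pi_{e',T}\,\pi_{e'',T},\qquad\text{where}\quad
\pi_{f,T}:=\prod_{T'\in A_f-T}(1-\chi_{T',f}).
\]
The root $e$ survives with probability $\pi_e(1)$, where $\pi_e:=\prod_{T\in A_e}(1-\chi_{T,e})$. Put $Q(t):=(1+2dt)^{-1/2}$, and note that $\int_0^1Q^2=\log(1+2d)/(2d)$.

\begin{lemma}\label{lem:tree}
Uniformly in $e$, $T\in A_e$ and $t\in[0,1]$, we have $\pi_e=(1+o(1))Q$, $\pi_{e,T}\le3Q$ and $\chi_{T,e}\le1/2$.
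\end{lemma}

\begin{proof}
Put $z_e:=\log(\pi_e/Q)$, so that $z(0)=0$. Consider the maximal initial interval on which $\|z\|\le\sqrt\theta$ and all $\chi_{T,e}\le1/2$. On it, $\pi_{e,T}=\pi_e/(1-\chi_{T,e})\le3Q$, and so $\chi_{T,e}\le9\int_0^1Q^2\le\theta$.

Use the time variable $u:=-\log Q(t)\le\log n$, whose derivative with respect to $t$ is $d\cdot Q^2$. Then
\[
\frac{\partial z_e}{\partial u}=1-\frac1d\sum_{T\in A_e}\frac{\exp(z_{e'}+z_{e''})}{(1-\chi_{T,e})(1-\chi_{T,e'})(1-\chi_{T,e''})}=-(Bz)_e+O(\theta),
\]
where we used $|A_e|/d=1+O(\theta)$ and $\|z\|^2\le\theta$. By variation of constants and $\|e^{-uB}\|\le K$, we get $\|z\|=O(K\theta\log n)=o(\sqrt\theta)$. Both defining inequalities are therefore strict on the interval, so it is all of $[0,1]$.
\end{proof}

\subsection{Coupling with the Process}

We decide whether the root survives by an ordered exploration, as in \cite{YYI}. Reveal the priorities of the children of the root, and \textbf{test} them in increasing order until one succeeds. To test a node, reveal the priorities of its successors, and test those of smaller priority in increasing order until one succeeds. A triple node is \textbf{seen} if its priority is revealed. A pair node is seen if it is the root or a child of a seen node. The exploration is \textbf{bad} if it sees an endangered triple, or if it sees two pair nodes with the same label.

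Suppose that we run the exploration with the true priorities of the labels, and that it sees no endangered triple. Then a tested node succeeds exactly when its label is selected. This follows by induction on the order in which tests finish. When $T$ is tested, all earlier triples through its parent pair have already failed. Since $T$ is not endangered, it is selected exactly when no earlier triple through its other two pairs is selected. So the root survives exactly when it belongs to the leave.

The true priorities are independent until a triple label is seen for a second time. At that point the exploration is bad, since two triple nodes have at most one common neighbour. We can therefore couple the true exploration with the independent one so that they give the same answer unless the latter is bad. The same holds for two roots with independent trees, if we also exclude the event that some pair label is seen in both.

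\begin{lemma}\label{lem:bad}
In the independent model, $\sum_e\Pr(\text{the exploration from $e$ is bad})\le nd^{O(1)}$. Moreover, for each uncovered pair $f$, $\sum_e\Pr(\text{the exploration from $e$ sees the label $f$})\le d^{O(1)}$.
\end{lemma}

\begin{proof}
A \textbf{chain} is a sequence $T_1,\dots,T_j$ of triple nodes, each a successor of the previous one. Write $t_i$ for the priority of $T_i$. If $j\ge2$ and $T_j$ is seen, then $T_1,\dots,T_{j-1}$ are tested. Hence the following \emph{chain event} holds: $t_2>\dots>t_{j-1}$ and, for each $2\le i\le j-1$, no successor of $T_{i-1}$ other than $T_i$ has priority less than $t_i$ and succeeds.

Given $t_2,\dots,t_{j-1}$, these conditions concern disjoint subtrees. By Lemma~\ref{lem:tree}, the $i$th one has probability at most $2(3Q(t_i))^2$. Integrating over the ordered priorities shows that the chain event has probability at most
\[
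\omega(j):=\frac{(10\log d\,/\,d)^{j-2}}{(j-2)!}.
\]
For $j\le1$ we take the chain event to be certain and put $\omega(j):=1$. A chain event depends only on priorities inside the subtree of $T_1$ and outside the subtree of $T_j$. For every constant $C$ depending only on $\cF$,
\begin{equation}\label{eq:sum}
\sum_{j\ge0}(Cd)^j\omega(j)\le d^{O(1)}.
\end{equation}

Summed over all roots, at most $(4d)^j$ chains of length $j$ lead from the root to a given triple label, or to a given pair label. This follows by choosing the labels backwards. Now \eqref{eq:sum} proves the second assertion. With \eqref{eq:sparse}, it also shows that endangered triples contribute at most $nd^{O(1)}$ to the first sum.

Suppose next that two seen pair nodes have the same label. Choose two such nodes at minimum distance, and let $f_0,T_1,f_1,\dots,T_j,f_j$ be the path between them. We claim that its labels form a cycle. Two distinct triples share at most one pair, so $j\ge3$. All $2j+1$ pair nodes adjacent to the $T_i$ are seen. By minimality, the only possible further coincidence among their labels is between the off-path pairs of $T_1$ and $T_j$. In that case $T_1$ and $T_j$ would have the same label. So would $f_1$ and $f_{j-1}$, contrary to minimality. This proves the claim.

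Consider the node of the path closest to the root. It is reached from the root by a chain of some length $a\ge0$, which includes that node if it is a triple node. The remaining triple nodes of the path form two chains of lengths $b,c\ge0$, with $b+c\in\{j-1,j\}$. The three chain events depend on disjoint sets of priorities, so they all hold with probability at most $\omega(a)\omega(b)\omega(c)$.

Given the cycle and $a,b,c$, there are at most $(4d)^a$ choices for the root and the first chain. Put $\mathcal C_j:=0$ for $j<3$. The total contribution of repeated labels is at most
\[
\sum_{a,b,c\ge0}(4d)^a\,(\mathcal C_{b+c}+\mathcal C_{b+c+1})\,\omega(a)\omega(b)\omega(c)\le nd^{O(1)},
\]
by \eqref{eq:sparse} and \eqref{eq:sum}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Z$ be the size of the leave, and put $\mu:=\sum_e\pi_e(1)$. We have $q(\sigma)=e^{-\alpha}+o(1)$, so Lemma~\ref{lem:tree} gives
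\[
\mu=(1+o(1))\frac{N}{\sqrt{2d}}=(1+o(1))\frac{n^2p}{2\sqrt{2np^2q}}=\left(\frac{e^{\alpha/2}}{2\sqrt2}+o(1)\right)n^{3/2}.
\]
The coupling for one root and Lemma~\ref{lem:bad} give $|\E Z-\mu|\le nd^{O(1)}$.

For two roots, the probabilities of seeing a common pair label sum to at most $Nd^{O(1)}$ over all ordered choices of the roots. This follows from independence and the second assertion of Lemma~\ref{lem:bad}. The probabilities that one of the two explorations is bad sum to at most $Nnd^{O(1)}$. Hence $|\E Z^2-\mu^2|\le Nnd^{O(1)}$, and so
\[
\E(Z-\mu)^2\le n^{5/2}d^{O(1)}.
\]
The exponent of $d=n^\eps$ depends only on $\cF$, so the right-hand side is $o(n^3)$ when $\eps$ is small. By Markov's inequality, w.h.p.\ $Z=\mu+o(n^{3/2})$. These estimates are uniform over the states on which we conditioned, and such a state occurs w.h.p.
\end{proof}

\end{document}
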